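\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\II}{\mathrm{I\!I}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cF}{\mathcal{F}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Rational Homotopy Types with Positive Ricci Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed simply connected manifold of dimension $n\equiv 3 \pmod 4$, $n\ge 400$, has the rational homotopy type of a closed simply connected manifold with $\Ric>0$. The same holds in every dimension $n\geq 400$ for manifolds of signature zero, under a condition on products of degree two classes which is satisfied when $b_2=0$. Formality is not assumed. We also show that in odd dimensions $n\ge400$, Bochner's condition $b_1=0$ is the only restriction that positive Ricci curvature places on the rational cohomology ring.

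The manifolds are glued from two pieces, collapsed along different symmetries, by following a path of Ricci positive metrics on their common boundary.
\end{abstract}

\maketitle

\section{Introduction}

We construct closed manifolds with positive Ricci curvature and prescribed rational homotopy type:

\begin{theorem}\label{t:main}
Let $X$ be a closed simply connected manifold of dimension $n\ge 400$. Assume that
\begin{enumerate}
\item the signature of $X$ is zero;
\item every product of classes in $H^2(X;\Q)$ which has degree $n$ or $(n-1)/2$ vanishes.
\end{enumerate}
Then $X$ has the rational homotopy type of a closed simply connected Riemannian manifold $(M^n,g)$ with $\Ric>0$.
\end{theorem}

\begin{remark}
For $n\equiv 3\pmod 4$ both assumptions are vacuous, so every simply connected closed manifold is covered. If $b_2(X)=0$, only the signature assumption remains.
\end{remark}

For cohomology rings in odd dimensions no assumption on $H^2$ is needed:

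\begin{theorem}\label{t:rings}
Let $H$ be a graded commutative Poincar\'e duality algebra over $\Q$ of odd formal dimension $n\ge 400$. Then $H$ is the rational cohomology ring of a closed oriented manifold with $\Ric>0$ if and only if $H^1=0$. In that case the manifold can be taken simply connected and formal.
\end{theorem}

A basic open problem asks whether positive Ricci curvature restricts the topology of a closed simply connected manifold more than positive scalar curvature does, see for instance \cite{Reiser}. Theorem \ref{t:main} settles its rational homotopy version in all large dimensions $4k+3$, and Theorem \ref{t:rings} settles its version for rational cohomology rings in all large odd dimensions. Without the curvature condition, the corresponding realization theorems are due to Sullivan \cite{Sullivan} and Barge \cite{Barge}. We make no claim about metrics on $X$ itself, and we have not tried to optimize the bound $400$.\\

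Sha and Yang \cite{ShaYang} showed that $\Ric>0$ does not bound the Betti numbers. Their surgery technique, and Perelman's gluing technique \cite{Perelman}, were developed by Wraith \cite{Wraith}, Crowley and Wraith \cite{CW}, Burdick \cite{Burdick} and Reiser \cite{Reiser}. This led to metrics on many connected sums of bundles, boundaries of plumbings and highly connected manifolds. Recently G. and P. H\"ohn \cite{Hoehn} proved that Ricci positive manifolds span the kernel of the $\hat A$-genus in rational spin bordism. Here we need to prescribe all cup products and higher products. In particular Theorem \ref{t:main} applies to manifolds with no self-map of degree greater than one, like those introduced in \cite{AL}.\\

Let us describe the proof. By a version of Goodwillie's vanishing theorem \cite{Goodwillie}, $X$ is rationally dominated by a circle bundle $X_0$ over a manifold $\partial(C\times D^2)$, where $C$ is a domain in a ball. Such a manifold has a Ricci positive metric with short circles. It is obtained by inserting thin copies of the Riemannian Schwarzschild metric, as in Anderson's surgeries \cite{Anderson}; compare also \cite{Zhou}. We call this operation drilling.

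The manifold $X_0$ has far too much homology, and the surgeries which remove the excess do not respect the circle actions. We therefore arrange that half of the homology of $X_0$ is carried by a region with an additional $O(3)$ symmetry, and perform the surgeries by drilling in its quotient. This requires very small two-spheres in that region, while they must keep a definite size elsewhere. The two geometries are joined by a long neck whose cross sections follow a path of Ricci positive metrics. Necks of this kind are used by Burdick \cite{Burdick} to deform convex boundaries, and by Bru\`e, Naber and Semola \cite{BNS1,BNS2} to pass from one isometric action to another.\\

Our method leaves the following cases open.

\begin{question}
Is every closed simply connected manifold of large dimension rationally equivalent to one with $\Ric>0$? In particular, what happens when the signature is nonzero?
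\end{question}

\begin{question}
Do Theorems \ref{t:main} and \ref{t:rings} hold for all $n\geq 5$?
\end{question}

In Section \ref{s:construction} we state the four main Propositions and use them to construct $M$. Its rational homotopy type is determined in Section \ref{s:topology}. Sections \ref{s:domination} and \ref{s:embedding} prove the topological Propositions. Section \ref{s:prelim} collects what we need on necks and circle bundles, and Section \ref{s:drilling} builds the metrics.

\section{The Construction for Theorems \ref{t:main} and \ref{t:rings}}\label{s:construction}

\subsection{Notation}

Homology has rational coefficients unless we say otherwise, and from now on $X$ is replaced by its rationalization. Its top cohomology class is $\omega$. A \emph{rational equivalence} is a map inducing isomorphisms on $\pi_0$, $\pi_1$ and on $\pi_j\otimes\Q$ for $j\geq2$. Such a map is an isomorphism on rational homology. A graded subspace of the homology of a Poincar\'e space is \emph{Lagrangian} if it is its own annihilator for the intersection form. Polyhedra are compact, and $I=[-1,1]$. Regular neighborhoods are smoothed as in \cite{Hirsch}, and corners are rounded.

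For a pair $(C,H)$ we define the \emph{spun space}
\[
\Sp_m(C,H)=(C\times S^m)\cup (H\times D^{m+1}).
\]
There is a natural splitting
\begin{equation}\label{e:split}
H_j(\Sp_1(C,H);\Z)=H_j(C;\Z)\oplus H_{j-1}(C,H;\Z),
\end{equation}
and $\Sp_1(C,H)$ is simply connected if $C$ is simply connected and $H\ne\emptyset$.

The boundary of a compact manifold $C$ will be divided into a \emph{wall}, which is empty unless specified, and a \emph{free boundary} $H$. We then write $\Sp_m(C)$ for the manifold $\Sp_m(C,H)$. It is closed if the wall is empty.

A codimension zero submanifold $C'\subseteq C$ containing a neighborhood of the wall is \emph{drilled from} $C$ if $\overline{C\setminus C'}$ is $2$-connected relative to its frontier. By \cite[Theorem 3]{Wall}, $C$ is then obtained from $C'$ by attaching handles of index at least three. Equivalently, $C'$ is obtained from $C$ by successively deleting tubular neighborhoods of properly embedded discs of codimension at least three. By general position, excision and the Hurewicz theorem, this holds in two situations:
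\begin{itemize}
\item[(D1)] $C'$ is the complement of an open regular neighborhood of a polyhedron of codimension at least three. We call it the \emph{exterior} of the polyhedron.
\item[(D2)] $C'$ is a regular neighborhood of the union of the wall and a polyhedron of codimension at least three, $C$ and $C'$ are simply connected, and $H_2(C,C';\Z)=0$.
\end{itemize}
Finally, a \emph{spun ball} is a manifold $Y^{N+1}=\Sp_1(C)$, where $C$ is the exterior of a polyhedron $R\subset\operatorname{int}D^N$ of codimension at least three. We may always replace $C$ by a PL homeomorphic smooth domain in $D^N$.

\subsection{The Steps of the Construction}

\subsubsection{\bf Step 1: A Dominating Manifold}

\begin{proposition}[Step 1: Domination]\label{p:domination}
Let $X$ be a simply connected rational Poincar\'e space of dimension $n\ge 400$.
\begin{enumerate}
\item Let $q=\lceil n/2\rceil$ and $\Gamma\subseteq H^q(X)$ be a subspace such that $\omega$ is not in the subalgebra generated by $H^2(X)$ and $\Gamma$. Then there are a spun ball $Y^{n-1}$, a circle bundle $X_0\to Y$ with nonzero rational Euler class, and a map $f:X_0\to X$ of nonzero degree such that the classes in $f^*\Gamma$ are pulled back from $Y$.
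\item If $X$ is formal, then there are a spun ball $Y^n$ and a map $f:Y\to X$ of nonzero degree.
\end{enumerate}
\end{proposition}

\subsubsection{\bf Step 2: The Symmetric Half}

We next find a submanifold of $Y$ which carries half of its homology, and a filling in which this half becomes contractible.

\begin{proposition}[Step 2: The Filling]\label{p:filling}
Let $Y^{N+1}$ be a spun ball with $N\geq 398$. Set $k=\lfloor N/2\rfloor$ and $d=2k-12$. There are a closed simply connected submanifold $Z\subset Y$ with tubular neighborhood $Z\times D^3$, a compact simply connected manifold $Q$ with $\partial Q=Z$, and a simply connected polyhedron $L\subset Z$ of dimension at most $k+1$, such that:
\begin{enumerate}
\item $H_2(Z;\Z)\to H_2(Q;\Z)$ is onto.
\item There are a finite complex $V_Y$ of dimension at most $N-k$ and a map $V_Y\to L$ which identifies $H_*(V_Y)$ with a Lagrangian subspace of $H_*(Y)$ containing $H_{\le k}(Y)$.
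\item $L$ has an embedding in the boundary of a $d$-ball $B^d$ with the following property. Every polyhedron in $B^d\times I^{11}$ which meets the boundary exactly in $L\times\{0\}$ embeds in $Q$, by a map which is the identity on $L$ and takes all other points to the interior.
\item The closed manifold $\overline{Y\setminus (Z\times D^3)}\cup (Q\times S^2)$ has a metric with $\Ric>0$ which is $O(3)$-invariant on $Q\times S^2$. The hypersurface $Z\times S^2$ is totally geodesic, and its induced metric has $\Ric>0$.
\end{enumerate}
\end{proposition}

\subsubsection{\bf Step 3: Embedding the Surgeries}

The complexes that we want to place in $Q$ have slightly more than half its dimension. Rationally, this is no obstacle.

\begin{proposition}[Step 3: Rational Embedding]\label{p:embedding}
Let $e\ge1$, $\kappa\ge 4e+10$, and let $B$ be a ball of dimension $2\kappa-2e$. Let $P\subset B$ be a polyhedron, possibly empty, and let $K$ be a connected complex obtained from $P$ by attaching finitely many cells, with $\dim K\le\kappa$. Then there are a polyhedron
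\[
P\times\{0\}\subseteq P^+\subset B\times I^{e+1},\qquad \dim P^+\le \dim K,
\]
meeting the boundary only in $(P\cap\partial B)\times\{0\}$, and a rational equivalence $P^+\to K$ which is the identity on $P$.
\end{proposition}

\subsubsection{\bf Step 4: Exchanging the Symmetry}

We regard $Z$ as the wall of $Q$. A hat denotes the preimage in a circle bundle.

\begin{proposition}[Step 4: The Metric]\label{p:metric}
Let $Y,Z,Q$ be as in Proposition \ref{p:filling}, and let $C_1$ be drilled from $Q$.
\begin{enumerate}
\item Let $X_0\to Y$ and $\hat C_1\to C_1$ be circle bundles which agree over $Z$ and have nonzero rational Euler class there. If $C_2$ is drilled from $\hat C_1$, with wall $\hat Z$, then
\begin{equation}\label{e:M}
M=\overline{X_0\setminus(\hat Z\times D^3)}\cup \Sp_2(C_2)
\end{equation}
has a metric with $\Ric>0$.
\item The manifold $\overline{Y\setminus(Z\times D^3)}\cup\Sp_2(C_1)$ has a metric with $\Ric>0$.
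\end{enumerate}
\end{proposition}

\subsection{Constructing $M$}\label{ss:M}

Let $X$ be as in Theorem \ref{t:main} and $q=\lceil n/2\rceil$. If $n$ is odd, put $\Gamma=H^q(X)$. If $n$ is even, the cup product form on $H^q(X)$ is hyperbolic, since it is symplectic or comes from a unimodular form of signature zero. By assumption (2), the products of degree two classes which lie in $H^q(X)$ span an isotropic subspace. We let $\Gamma$ be a maximal isotropic subspace containing it. In both cases the subalgebra generated by $H^2(X)$ and $\Gamma$ vanishes in degree $n$.

Take a rational homology decomposition of $X$ and keep the cells of dimension less than $q$, together with $q$-cells spanning the annihilator of $\Gamma$. We get a simply connected rational space $X'\to X$ whose homology is a Lagrangian subspace of $H_*(X)$.

Apply Proposition \ref{p:domination}(1), and then Proposition \ref{p:filling} with $N=n-2$, so that $N-k=q-1$. Let $V\to V_Y$ be the pulled back circle bundle. It has dimension at most $q$ and maps to $\hat L\subset X_0$. The only obstruction to lifting $V\to X_0\to X$ to $X'$ is the pullback of $\Gamma$ to $H^q(V)$. This factors through $H^q(V_Y)=0$, so we may fix a lift $V\to X'$.\\

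{\bf The polyhedron.} We use Proposition \ref{p:embedding} three times, with $\kappa=k+3\ge q+1$. Taking $e=19$, we replace $V$ by a rationally equivalent polyhedron in the interior of $B^d$. Taking $e=9$, we find polyhedra $P_1,P_2\subset B^d\times I^{10}$ such that
\begin{itemize}
\item $P_1\supset L\sqcup V$ is rationally equivalent, relative to $L\sqcup V$, to the mapping cylinder of $V\to L$;
\item $P_2\supset V$ has a rational equivalence to $X'$ extending the chosen lift.
\end{itemize}
For the second, we first attach finitely many cells of dimension at most $q+1$ to $V$ to obtain a complex rationally equivalent to $X'$. Using an eleventh coordinate, replace $P_1$ by $P_1\times\{0\}$ and $P_2$ by $(V\times[0,\frac12])\cup(P_2\times\{\frac12\})$. Then $P_1\cap P_2=V$. By Proposition \ref{p:filling}(3) we may regard $P_1\cup P_2$ as a subset of $Q$.

Let $C_1$ be a regular neighborhood of $Z\cup P_1\cup P_2$. It is simply connected, and it is drilled from $Q$ by (D2) and Proposition \ref{p:filling}(1).\\

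{\bf The circle bundle.} Extend $\hat Z\to Z$ over $P_1$ using the retraction $P_1\to L$. The map $V\to\hat L$ trivializes the bundle over $V$, so it extends trivially over $P_2$, and hence over $C_1$. Set
\[
P=\hat P_1\cup (P_2\times\{1\})\subset \hat C_1,
\]
and let $C_2$ be a regular neighborhood of $\hat Z\cup P$. The fundamental group of $\hat Z\cup \hat P_1$ is generated by the fiber. The fiber comes from $\pi_1(V)$, so it dies in $P_2$, and $C_2$ is simply connected. The cells of $(\hat C_1,C_2)$ are those of $(P_2,V)\times(S^1,1)$, and $(P_2,V)$ is $1$-connected. Hence $C_2$ is drilled from $\hat C_1$ by (D2).

We define $M$ by \eqref{e:M}. It has $\Ric>0$ by Proposition \ref{p:metric}(1). Note that by construction there is a rational homology equivalence, relative to $\hat L$, from $P$ to the homotopy pushout:
\begin{equation}\label{e:pushout}
P\longrightarrow \hat L\cup_V X'.
\end{equation}

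{\bf The formal case.} In Theorem \ref{t:rings} the condition $H^1=0$ is necessary by Bochner's theorem. Conversely, let $X$ be the simply connected formal space with cohomology $H$, and define $\Gamma=H^q(X)$ and $X'$ as above. We use Proposition \ref{p:domination}(2) and omit the circle bundle. Thus $N=n-1$, $X_0=Y$, $\hat Z=Z$, $\hat L=L$ and $V=V_Y$. Now $\dim V<q$, so the lift $V\to X'$ exists. Proposition \ref{p:embedding} with $e=9$ gives $P\subset Q$ satisfying \eqref{e:pushout}. We let $C_2=C_1$ be a regular neighborhood of $Z\cup P$, and \eqref{e:M} has $\Ric>0$ by Proposition \ref{p:metric}(2).

\section{The topology of $M$}\label{s:topology}

Given the four Propositions, the next lemma completes the proofs of Theorems \ref{t:main} and \ref{t:rings}. It rests on the fact that $X_0$ behaves homologically like a twisted double of $V$, compare \cite{Winkelnkemper}.

\begin{lemma}
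The manifold $M$ is simply connected and has a rational equivalence to $X$.
\end{lemma}

\begin{proof}
Pushing $\hat L$ off itself in $\hat Z\times D^3$ defines a map
\[
\mathcal D: H_j(V)\to H_j(X_0\setminus \hat L)\cong H^{n-j}(X_0,\hat L)\to H^{n-j}(X_0,V).
\]
The analogous map for $V_Y\to Y$ is an isomorphism. Indeed $H^*(Y,V_Y)$ is the annihilator of the Lagrangian subspace $H_*(V_Y)$, and the map is the restriction of Poincar\'e duality. These maps commute up to sign with the Gysin sequences, so $\mathcal D$ is an isomorphism by the five lemma.

It follows that $H_*(V)\to H_*(X')$ is onto. For if $x\in H^*(X)$ vanishes on $V$, then $f^*x$ is Poincar\'e dual to a class coming from $V$. Since $\deg f\neq0$, the dual of $x$ lies in the Lagrangian $H_*(X')$, and so $x$ vanishes on $X'$. Let $K_j=\ker(H_j(V)\to H_j(X'))$.

Consider the cobordism from $X_0$ to $M$ given by
\[
W=(X_0\times[0,1])\cup_{\hat Z\times D^3\times\{1\}}(C_2\times D^3).
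\]
It is simply connected. Up to homotopy, $M$ is obtained from $W$ by deleting a polyhedron of codimension at least three, so $M$ is simply connected. By \eqref{e:pushout} there is a rational homology equivalence $W\to X_0\cup_VX'$, which we use to identify homology groups. In particular $f$ extends over $W$, and we obtain a map $M\to X$ of nonzero degree. It is injective in cohomology, so it remains to compare Betti numbers.

Since $H_*(X')$ injects into $H_*(X)$, we have exact sequences
\[
0\to H_j(X')\to H_j(W)\to H_j(X_0,V)\to 0,
\]
and $\mathcal D$ identifies the last group with $H_{n-j}(V)^*$. On the other hand, duality in $W$ gives
\[
H_j(W,M)\cong H_{n+1-j}(W,X_0)^*=H_{n+1-j}(X',V)^*=K_{n-j}^*.
\]
We claim that $H_j(W)\to H_j(W,M)$ is the composition $H_j(W)\to H_{n-j}(V)^*\to K_{n-j}^*$. This map is given by intersection numbers. Represent a class of $H_j(W)$ by a chain in $X_0\times\{1\}$ together with a chain in $P\times\{0\}\subset C_2\times D^3$. Represent a class of $H_{n+1-j}(W,X_0)$ by a chain in $P\times\{p\}$, with $p\ne0$ interior to $D^3$, continued along $[0,1]$. They meet only where the first chain meets the pushed off boundary of the second, which is the definition of $\mathcal D$.

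Therefore $H_j(W)\to H_j(W,M)$ is onto for every $j$, and $H_j(M)$ is its kernel. We conclude that $b_j(M)=b_j(X')+b_{n-j}(X')=b_j(X)$.
\end{proof}

\section{Domination by spun balls}\label{s:domination}

Here we prove Proposition \ref{p:domination}. We use Sullivan models as in \cite{FHT} and write $\langle A\rangle$ for the spatial realization of $A$.

\subsection{Classes of nonzero weight}

\begin{lemma}\label{l:weight}
Let $A=(\Lambda U,d)$ be a Sullivan algebra of finite type with $U=U^{\ge2}$ and $dU^2=0$. Let $\theta$ be a derivation of degree zero commuting with $d$, and let $\eta$ be a cocycle of degree $N+1\geq 7$ with $[\theta\eta]\neq0$. Then there are a spun ball $Y^{N+1}$ and a map $Y\to\langle A\rangle$ under which $[\eta]$ pulls back to a nonzero class.
\end{lemma}

\begin{proof}
Let $E=\Lambda(U\oplus\bar U)$ be the model of the free loop space. Thus $|\bar x|=|x|-1$, the derivation $s$ is defined by $sx=\bar x$, $s\bar x=0$, and $ds+sd=0$. The $A$-linear map $A\otimes \bar U\to A$, $\bar x\mapsto\theta x$, is a chain map up to sign and takes $s\eta$ to $\theta\eta$. Hence
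\begin{equation}\label{e:seta}
[s\eta]\ne0\quad\text{in } H^N(A\otimes\bar U).
\end{equation}

{\bf A pair of spaces.} Let $x_1,\dots,x_b$ be a basis of $U^2$, and put $\tilde E=E\otimes\Q[c_1,\dots,c_b]$ with $|c_i|=0$ and $dc_i=\bar x_i$. Grade $\tilde E$ by \emph{order}, the total degree in $\bar U$ and the $c_i$. The differential preserves order. The projection to $E'=\tilde E/(c_i,\bar x_i)$ is a surjective quasi-isomorphism onto a Sullivan algebra generated in degrees at least two. It therefore has an order preserving section. Setting $\bar U=0$ gives morphisms
\[
E'\xrightarrow{\ \simeq\ }\tilde E\longrightarrow A[c]=A\otimes\Q[c_1,\dots,c_b].
\]
For $\ell\ge1$ let $A_\ell\subset A$ consist of all elements of degree greater than $\ell+1$, together with a complement of the coboundaries in degree $\ell+1$. Put $A_0=A$. Then
\[
J=\bigoplus_{\ell\geq0} A_\ell\otimes\Q[c]_\ell
\]
is a differential subalgebra of $A[c]$ with $J^0=\Q$ and $J^1=0$. It contains the image of $E'$, because elements of order $\ell$ in $E'$ have degree at least $2\ell$, and $A_1=A^{\ge2}$. We have $H(A_\ell)=H^{>\ell}(A)$ for $\ell\ge1$. So there is a finite set $F\subset\Q^b$ for which evaluation $H^j(J)\to H^j(A)^F$ is injective when $j\le N+2$.

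Realize $E'\to J\to A^F$ by inclusions of spaces $\cF\subset\cJ\subset\cE$. Here $\cJ$ and $\cE$ are simply connected and rational, and $\cF$ is a disjoint union of copies of $\langle A\rangle$. Geometrically, $\cE$ is the universal cover of the free loop space and $\cF$ consists of lifts of the constant loops.

With $t$ the class of the circle, a model of $\Sp_1(\cE,\cF)$ is the algebra of those $y+ty'\in\tilde E\otimes\Lambda t$ for which $y'$ vanishes in $A^F$. The morphism $a\mapsto a+t\,sa$ therefore defines a map $\Sp_1(\cE,\cF)\to\langle A\rangle$. It is enough to find an exterior $C\subset D^N$ and a map $(C,\partial C)\to(\cE,\cF)$ on which $[s\eta]\in H^N(\cE,\cF)$ is nonzero.\\

{\bf The class $[s\eta]$ is detected by a sphere.} In order one and degree $N$, the relative cohomology of $E'\to J$ agrees with that of $\tilde E\to A[c]$, which is $H^N(A\otimes\bar U)$. By \eqref{e:seta}, $[s\eta]$ comes from a nonzero class of order one in $H^N(\cE,\cJ)$.

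The homotopy fiber of $E'\to J$ is a nonunital model of $\cE/\cJ$. It is graded by order, and is acyclic in order zero. Discard this part and project to order one, where the product is zero. We obtain a morphism to $\tilde H^*(S^N)$ which is nonzero on our class. Thus the class is nonzero on $\pi_N(\cE/\cJ)$.

Let $T$ be obtained from $\cE$ by attaching a separate cone on each component of $\cF$. It is simply connected and rational. For $j\le N+1$ the map $H_j(\cJ,\cF)\to H_{j-1}(\cF)$ is injective by the choice of $F$, so the sequence
\[
0\to H_j(\cJ,\cF)\to H_j(\cE,\cF)\to H_j(\cE,\cJ)\to0
\]
is exact. The suspensions of the components of $\cF$ are wedges of rational spheres. Pinch them off the cones, and project to a subwedge $S$ whose homology is $H_j(\cJ,\cF)$ for $2\le j\le N+1$. The resulting map $T\to(\cE/\cJ)\vee S$ is a homology isomorphism through degree $N+1$. Hence $\pi_N(T)\to\pi_N(\cE/\cJ)$ is onto, and some map $S^N\to T$ detects $[s\eta]$.\\

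{\bf The domain.} Cut $S^N$ along the preimage of a generic level of the cones. This gives $S^N=C\cup\Omega$ and a map $(C,\partial C)\to(\cE,\cF)$ detecting $[s\eta]$. The boundary of each component of $\Omega$ maps to a single component of $\cF$, which is simply connected. So the map $\partial C\to\cF$ extends over the $2$-skeleton of $\Omega$. Add a regular neighborhood of this skeleton to $C$. The value of $[s\eta]$ is unchanged, and $C$ is now the exterior of the dual polyhedron, of dimension at most $N-3$. Finally, after a homotopy, a small ball in $C$ maps to a point of $\cF$, and we delete its interior.
\end{proof}

\subsection{Proof of Proposition \ref{p:domination}}

If $X$ is formal, its bigraded model \cite{HS} has a derivation acting on $H^j(X)$ as multiplication by $j$. Part (2) follows from Lemma \ref{l:weight} with $\eta=\omega$.

For part (1), let $U_0=H^2(X)\oplus\Gamma$ with zero differential, and let $A=\Lambda U_0\otimes\Lambda U$ be a relative minimal model of $X$ over $\Lambda U_0$. Then $U=U^{\ge3}$. Define $\bar U$ and $s$ as before, with $sU_0=0$, and set
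\[
A'=\big(A\otimes\Lambda\bar U\otimes\Q[z],\ D=d+zs\big),\qquad |z|=2.
\]
This is the relative form of the model for equivariant free loop spaces in \cite{VB}. Its generators have degree at least two, and those of degree two are closed. Give $A$ weight $0$, $\bar U$ weight $1$ and $z$ weight $-1$. Then $D$ preserves weight, and $\eta=s\omega$ is a cocycle of degree $n-1$ and weight one.

We claim that $[\eta]\neq0$; this is the argument behind \cite{Goodwillie}. The weight zero part of $A'$ is $\Lambda U_0\otimes\Lambda(U\oplus z\bar U)=\Lambda U_0\otimes\Lambda(U\oplus DU)$, whose cohomology is $\Lambda U_0$. If $\eta=D\xi$ with $\xi$ of weight one, then $\omega-z\xi$ is a cocycle of weight zero. It is then cohomologous to an element of $\Lambda U_0$. Setting $z$ and $\bar U$ equal to zero contradicts the assumption on $\omega$.

Lemma \ref{l:weight}, with $\theta$ the weight derivation, gives a spun ball $Y^{n-1}\to\langle A'\rangle$ on which $\eta$ is nonzero. We may assume that $z$ is nonzero on $Y$ as well. Otherwise add an isolated point to $R$. This adds a summand $S^2\times S^{n-3}$ to $Y$, and we map it through a two-sphere on which $z\neq0$. After rescaling by the weights, $z$ pulls back to an integral class, the Euler class of a circle bundle $X_0\to Y$.

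The algebra $A'\otimes\Lambda t$, with $Dt=z$, maps to the forms on $X_0$. The formula $a\mapsto a-t\,sa$ defines a morphism $A\to A'\otimes\Lambda t$, and hence a map $f:X_0\to X$. The fiber integral of $f^*\omega$ is $\pm\eta$, so $f$ has nonzero degree. Since $s\Gamma=0$, the classes $f^*\Gamma$ come from $Y$. \qed

\section{Embedding half of the homology}\label{s:embedding}

\subsection{Proof of Proposition \ref{p:embedding}}

The statement is a rational variant of Stallings' embedding up to homotopy \cite{Stallings}. We need the intersection theory of Hatcher and Quinn \cite[Section 2]{HQ}, which we recall for spheres.

Let $\Sigma^m$ be a connected stably framed manifold and $2m>3p+3$. Classes in $\pi_p(\Sigma)$ are represented by immersions with trivial normal bundle. Two of them have an intersection class $\lambda(a,b)\in\Omega^{\rm fr}_{2p-m}(\Omega\Sigma)$, which is biadditive and homotopy invariant. Each has a self-intersection class $\mu(a)$, in a normal bordism group of the homotopy orbits $(\Omega\Sigma)_{h\Z/2}$. If all $\mu(a_i)$ and $\lambda(a_i,a_j)$ vanish, then the $a_i$ are represented by disjoint embeddings.

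The transfer of $\mu(a)$ to the double cover is $\lambda(a,a)$, and $\mu(a+b)-\mu(a)-\mu(b)$ is the image of $\lambda(a,b)$. So if $\lambda(a,a)=0$, then $\mu(a)$ is torsion and $\mu(\ell a)=\ell\mu(a)$. Consequently:
\begin{equation}\label{e:HQ}
\text{if $\lambda(a_i,a_j)=0$ for all $i,j$, then nonzero multiples of the $a_i$ embed disjointly.}
\end{equation}

The cells of $K$ of dimension at most $\kappa-e$ can be embedded, up to homotopy relative to $P$, in $B\times[0,1)$ by general position. At most $e$ dimensions of cells remain, and we add each at the cost of one more coordinate.

Suppose then that $P'$ is a connected polyhedron in a ball $B^m$, with $m>2\kappa-2e$, and that it is rationally equivalent to the relative $p$-skeleton of $K$, where $\kappa-e\le p<\kappa$. Nonzero multiples of the attaching maps of the $(p+1)$-cells lift to classes $\alpha_i\in\pi_p(P')$. It suffices to attach cells along nonzero multiples of the $\alpha_i$. Indeed, the five lemma on universal covers shows that the result is rationally equivalent to the next skeleton.

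Let $G$ be a regular neighborhood of $P'$. Let $\Sigma$ be the frontier of $G\times I$ in $B^m\times[-2,2]$, and let $E$ be the closure of its complement. By general position, both $E$ and the map $\Sigma\to G\times I$ are $(\kappa-2e)$-connected. Let $\alpha_i^\pm$ be the copy of $\alpha_i$ in $G\times\{\pm1\}$, and put
\[
a_i=\alpha_i^++\alpha_i^-\in\pi_p(\Sigma).
\]
This class is $2\alpha_i$ in $G\times I$, and is zero in $E$. The two copies of $G$ are disjoint, and their stable framings as parts of $\Sigma$ differ by a reflection. Since $2p-m<2e$, the bordism groups of $\Omega\Sigma$ and $\Omega G$ agree in that degree. Therefore
\[
\lambda(a_i,a_j)=\lambda(\alpha_i,\alpha_j)-\lambda(\alpha_i,\alpha_j)=0.
\]
By \eqref{e:HQ} there is an embedded wedge of spheres $S\subset\operatorname{int}\Sigma$ representing nonzero multiples of the $a_i$.

Extend $S$ to a general position map of its cone into $E$, sending all points off $S$ to the interior. The singular set has dimension at most $2e-2$. It lies in a truncated subcone, whose image has dimension at most $2e-1$ and is null-homotopic in $\operatorname{int} E$. Attach a cone to this image. As $\kappa\ge4e+10$, general position makes the new cone embedded and otherwise disjoint from what we have. Collapsing it shows that the resulting polyhedron $\Delta\subset E$ is contractible, and $\Delta\cap(G\times I)=S$.

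Thus $(G\times I)\cup\Delta$ has the required homotopy type. It collapses to the union of $P'$, $\Delta$ and the mapping cylinder of $S\to P'$, which has the required dimension and boundary behavior. \qed

\subsection{Moving a polyhedron into a domain}

\begin{lemma}\label{l:move}
Let $R,P\subset\operatorname{int}D^N$ be polyhedra with $\dim R\le N-3$ and $\dim P\le k$, where $2k\le N$ and $N\ge 8$. Let $\phi:P\to \operatorname{int}D^N\setminus R$ be a map. Then there is a PL homeomorphism $h$ of $D^N$ such that $h(P)$ misses $R$ and $h|_P$ is homotopic to $\phi$ in the complement of $R$.
\end{lemma}

\begin{proof}
Put $O=\operatorname{int}D^N$. A regular neighborhood of $P$ has handles of index $p\le k$, and we move them one at a time. Suppose that the union $K$ of the earlier handles misses $R$, and that $\phi$ is the inclusion on $K$. The attaching sphere of the next handle bounds a disc in $O\setminus R$, given by $\phi$, and a disc in $O\setminus \operatorname{int}K$, its core.

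The inclusions of $O\setminus(R\cup K)$ into $O\setminus R$ and into $O\setminus K$ are $(N-k-1)$-connected and $2$-connected, respectively. Since $O$ is contractible, the Blakers--Massey theorem shows that
\[
O\setminus(R\cup K)\to(O\setminus R)\times(O\setminus K)
\]
is $(N-k)$-connected. So there is a disc missing $R\cup\operatorname{int}K$ which is homotopic, relative to its boundary, to each of the two given discs in the respective space.

The complement of $R\cup K$ is simply connected and $2p\le N$, so Irwin's theorem lets us take this disc embedded. The complement of $K$ is $2$-connected, so by Zeeman's unknotting theorem the disc is ambient isotopic to the core, relative to $K$. See \cite[Chapters 8 and 10]{Hudson} for both theorems. Apply the isotopy and make the handle thin.
\end{proof}

\subsection{Proof of Proposition \ref{p:filling}(1)--(3)}\label{ss:filling}

Write $Y=\Sp_1(C)$, with $C$ the exterior of $R$, and put $\kappa=k+3$.\\

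{\bf A skeleton of $(C,\partial C)$.} Take a point of $\partial D^N$, and the $(N-k-2)$-skeleton of every other component of $\partial C$. Apply Proposition \ref{p:embedding} to each component, with $e=45$. We get a polyhedron $P_H$ inside a ball of dimension $2\kappa-44$, with a map to $\partial C$. Attach cells of dimension at most $k$ to $P_H$ so as to make the map to $C$ $k$-connected, and apply the Proposition with $e=22$. Finally use one more coordinate to attach a collar $P_H\times[0,1]$ reaching the boundary.

The outcome is a simply connected polyhedron $P_C$ of dimension at most $k$ in a ball $B$ of dimension $2\kappa-20=d-2$, with $P_C\cap\partial B=P_H$. It has a map $\phi:(P_C,P_H)\to(C,\partial C)$ such that
\[
H_j(C,P_C)=0\ \text{ for } j\le k,\qquad H_j(\partial C,P_H)=0\ \text{ for } j\le N-k-2.
\]
We set
\[
L=\Sp_1(P_C,P_H)\subset\partial(B\times D^2),\qquad B^d=B\times D^2.
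\]

By \eqref{e:split}, $H_j(L)\to H_j(Y)$ is an isomorphism for $j<k$ and is onto for $j=k$. If $N=2k+1$, its image in degree $k+1$ is the summand $H_k(C,\partial C)$. This has half the dimension of $H_{k+1}(Y)$ by Lefschetz duality. It is isotropic, since we are about to place $L$ in a submanifold with trivial normal bundle.

Choose a finite simply connected complex $V'$ of dimension less than $k$, with a map to $L$ which is an isomorphism on $H_{<k}$. The rational Hurewicz map of $(L,V')$ is onto in degrees $k$ and $k+1$. So we can attach cells to $V'$ representing a basis of $H_k(Y)$ and, if $N$ is odd, a basis of the above summand. This gives $V_Y$, and proves (2).\\

{\bf Putting it in a flat disc.} Let $\Sigma\subset D^N$ be the standard disc of codimension three, and embed $B'=B\times I^{N-1-d}$ in its interior. Note that $N-1-d\ge11$. By Lemma \ref{l:move}, after moving $R$, we may assume that $P_C\subset B'$ misses $R$ and that its inclusion is homotopic to $\phi$. Choose a tube $\Sigma\times D^3$ so thin that $P_C\times D^3$ misses $R$.

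Restrict the homotopy to $P_H$ and continue it through a regular neighborhood of $R\cup\partial D^N$. We get the mapping cylinder $T$ of a map $P_H\to R\cup\partial D^N$. It has dimension at most $N-k-1$. By general position it is embedded, starts at $P_H\times\{p\}$ with $p\in\partial D^3$, and otherwise misses $P_C\times D^3$. Put
\[
R'=R\cup T\cup(P_H\times D^3).
\]
Since $R'\cup\partial D^N$ collapses to $R\cup\partial D^N$, the exterior of $R'$ is $C$ minus a collar, and we call it $C$ again. After shortening the collar of $P_H$, the pair $(P_C,P_H)$ lies in $(C,\partial C)$. By the choice of $T$, the inclusion represents $\phi$ as a map of pairs.

A PL map to $D^3$ is a product over a small generic ball. So, after passing to a parallel thinner tube and an isotopy,
\[
R'\cap(\Sigma\times D^3)=(R_0\sqcup P_H)\times D^3,
\]
where $R_0\subset\Sigma$ has codimension at least three and misses $P_C$. Let $N_0$ and $N_H$ be regular neighborhoods of $R_0$ and $P_H$ in $\Sigma$, and let
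\[
G_1=\overline{\Sigma\setminus N_H},\qquad G=\overline{G_1\setminus N_0}.
\]
Shrinking $B$ along the collar, we arrange that $B'\subset G_1$ and $(P_C,P_H)\subset(G,\partial N_H)$. Now $C$ meets the tube in $G\times D^3$. Hence $Z=\Sp_1(G)$ has a neighborhood $Z\times D^3$ in $Y$. It is simply connected and contains $L$.\\

{\bf The filling.} For small $\epsilon>0$ define
\[
C_+=\overline{(G_1\times[0,1])\setminus(N_0\times[0,\epsilon])},\qquad Q=\Sp_1(C_+),
\]
where the wall of $C_+$ is $G\times\{0\}$. Then $\partial Q=Z$. The space $C_+\simeq G_1$ is $2$-connected, because $P_H$ has large codimension. Every component of its free boundary meets $\partial G$. So $Q$ is simply connected, and (1) follows from \eqref{e:split}.

The manifold $\Sp_1(G_1\times[0,1])$, with wall $G_1\times\{0\}$, is PL homeomorphic to $G_1\times D^2$ relative to the boundary. It agrees with $Q$ outside an $\epsilon$-collar over $N_0\times S^1$. A polyhedron as in (3) lies in $B'\times D^2\subset G_1\times D^2$ and meets the boundary only in $L$. It therefore misses this collar when $\epsilon$ is small. As $Q$ does not depend on $\epsilon$ up to homeomorphism relative to $Z$, this proves (3). \qed

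\section{Preliminaries on necks and circle bundles}\label{s:prelim}

Second fundamental forms are taken with respect to the outward normal, so that convex means $\II\ge0$.

\subsection{Warped products and conformal changes}

The Ricci tensor of $g+u^2g_{S^m}$ has no mixed terms. Its horizontal part and its vertical eigenvalue are
\begin{equation}\label{e:warped}
\Ric_g-m\frac{\Hess u}{u},\qquad (m-1)\frac{1-|\nabla u|^2}{u^2}-\frac{\Delta u}{u}.
\end{equation}
In particular, $\Ric>0$ is preserved when $u$ is multiplied by a constant in $(0,1]$. In dimension $n$, the change from $g$ to $e^{-2F}g$ adds to the Ricci tensor
\begin{equation}\label{e:conformal}
(n-2)(\Hess F+dF\otimes dF)+\big(\Delta F-(n-2)|dF|^2\big)g.
\end{equation}
Near the boundary, take $F$ to be a small positive multiple of the distance to it. This makes a convex boundary strictly convex, by a $C^2$-small change which preserves the boundary metric.

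\subsection{Necks}

Perelman's theorem \cite{Perelman}, see also \cite[Theorem A]{RW}, says that two manifolds with $\Ric>0$ can be glued along isometric compact boundary components, keeping $\Ric>0$, if the sum of the second fundamental forms is positive. The metric changes only near the seam. The smoothing acts on the normal variable alone, so it preserves isometric actions.

The next lemma is known, compare \cite{Burdick} and \cite[Section 7]{BNS1}.

\begin{lemma}\label{l:neck}
Let $h_s$, $s\ge0$, be a smooth path of metrics with $\Ric>0$ on a closed manifold $\Sigma$, constant for $s\geq1$. If $\delta$ is small and $r_0$ is large, then
\[
dr^2+r\,h_{\delta\log(r/r_0)},\qquad r\geq r_0,
\]
has $\Ric>0$, and its level sets are strictly convex with respect to $\partial_r$. After rescaling, such a neck can be glued to any compact manifold with $\Ric>0$ along a convex boundary component isometric to $(\Sigma,h_0)$.

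Consequently, if two compact manifolds have $\Ric>0$ and convex boundary $\Sigma$, and their boundary metrics are joined by a path of metrics with $\Ric>0$, then their union has a metric with $\Ric>0$.
\end{lemma}

\begin{proof}
The shape operator of a level set is $(1+O(\delta))/2r$. Hence the radial Ricci curvature is $(\frac14\dim\Sigma+O(\delta))r^{-2}$. On unit vectors, the mixed terms are $O(\delta r^{-3/2})$, and the tangential terms are at least $cr^{-1}-O(r^{-2})$ with $c>0$. This proves positivity.

After dividing the metric by $r_0$, the inner boundary is $(\Sigma,h_0)$ and its principal curvatures are $O(r_0^{-1/2})$. Make the given boundary strictly convex, then take $r_0$ large and apply Perelman's theorem. For the last statement, apply it again at the outer end.
\end{proof}

\subsection{Circle bundles}

Let $\vartheta$ be a connection with curvature $\Omega$ on a circle bundle over a compact manifold with $\Ric_g>0$. Consider the metric
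\[
g_{\epsilon,\varphi}=g+\epsilon^2e^{2\epsilon^2\varphi}\vartheta^2.
\]
By \cite[Lemma 1.3]{GPT}, the horizontal, mixed and vertical parts of its Ricci tensor, on unit vectors, are
\[
\Ric_g+O(\epsilon^2),\qquad \pm\tfrac\epsilon2\,d^*\Omega+O(\epsilon^3),\qquad \epsilon^2\big(\tfrac12|\Omega|^2-\Delta\varphi\big)+O(\epsilon^4).
\]
Thus it has $\Ric>0$ for all small $\epsilon$ provided that
\begin{equation}\label{e:bundle}
\Delta\varphi<\tfrac12|\Omega|^2-\tfrac14\Ric_g^{-1}(d^*\Omega,d^*\Omega).
\end{equation}
Over a closed connected $(\Sigma,h)$ with $\Ric>0$ and nonzero rational Euler class, take $\Omega_0$ harmonic and $\varphi_0$ such that $\frac12|\Omega_0|^2-\Delta\varphi_0$ is a constant $c_0>0$. Then $h_{\epsilon,\varphi_0}$ has $\Ric>0$ for small $\epsilon$. We need a version with boundary.

\begin{lemma}\label{l:bundle}
Let $(E,g)$ be compact and connected, with $\Ric>0$ and $\dim E\ge4$. Let $(\Sigma,h)$ be a convex boundary component with $\Ric_h>0$, and let $\hat E\to E$ be a circle bundle whose rational Euler class is nonzero on $\Sigma$. Then $\hat E$ has a metric with $\Ric>0$ for which $\hat\Sigma$ is strictly convex and homothetic to $h_{\epsilon,\varphi_0}$, with $\epsilon$ as small as we wish. Over the other boundary components, the second fundamental form is $\II\oplus0$, up to scale.
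\end{lemma}

\begin{proof}
Attach the neck $dr^2+rh$ of Lemma \ref{l:neck}. Choose a connection whose curvature equals $\Omega_0$ far out on the neck, and annihilates the normal along the other boundary components. On the neck $\Omega_0$ is coclosed. Let $\varphi_1$ be supported in the neck and equal to $\varphi_0/r$ for large $r$. For $\varphi=\varphi_1$, the right side of \eqref{e:bundle} exceeds the left by $c_0r^{-2}+O(r^{-3})$. This is at least $\frac12c_0r^{-2}$ for $r\ge r_1$, say.

We correct $\varphi_1$ by a function $\psi$. On $\{r\le r_1+1\}$ solve $\Delta\psi=-1$, with Dirichlet condition at $r=r_1+1$ and Neumann condition on the other components. Take a regularized minimum with a steep, strictly superharmonic function of $r$, so that $\psi$ is radial near $r=r_1+1$. Then multiply by a large constant, so that $\varphi_1+\psi$ satisfies \eqref{e:bundle} on this compact region. Continue $\psi$ radially with $\Delta\psi\le\frac14c_0r^{-2}$, and with equality for large $r$.

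Since $\Delta\psi=r^{-j/2}(r^{j/2}\psi')'$ with $j=\dim\Sigma\ge3$, the function $r\psi'$ tends to a positive constant. Hence $\varphi=\varphi_1+\psi$ has $\partial_r\varphi>0$ on some level $r=r_2$. Cut the neck there and normalize $\psi(r_2)=0$. For small $\epsilon$, the metric $g_{\epsilon,\varphi}$ has the stated properties, with boundary metric $r_2\,h_{\epsilon/\sqrt{r_2},\varphi_0}$.
\end{proof}

\begin{remark}\label{r:equivariant}
Suppose that $E=C\times S^2$ has a metric $g+v^2g_{S^2}$ and that the bundle is pulled back from $C$. Then all choices can be made $O(3)$-invariant, and the result is a warped product on $\hat C\times S^2$. Moreover $\Omega_0$ and $\varphi_0$ are pulled back from the boundary of $C$, and do not change when $v$ is multiplied by a constant.
\end{remark}

\section{Drilling}\label{s:drilling}

Let $C$ be a compact manifold whose wall is a union of boundary components, and let $m\in\{1,2\}$. We call a metric $g$ and a positive function $u$ on $C$ \emph{$m$-admissible} if the free boundary is strictly convex and
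\begin{equation}\label{e:admissible}
u\Ric_g-m\Hess u>0,\qquad\text{and}\qquad \Delta u<0\ \text{ if } m=1.
\end{equation}
In terms of $\bar g=g+u^2g_{T^m}$ on $C\times T^m$, with $T^m$ flat, this says that $\Ric_{\bar g}$ is positive on horizontal vectors, and also on vertical ones if $m=1$. Conformal changes will be applied to $\bar g$.

\subsection{Deleting a submanifold}

\begin{lemma}\label{l:drill}
Let $(g,u)$ be $m$-admissible on $C$. Let $S\subset C$ be a compact neat submanifold of codimension $c\ge3$, disjoint from the wall. Then the complement of a tubular neighborhood of $S$ carries an $m$-admissible pair, equal to $(g,u)$ outside a small neighborhood of $S$ and of the free boundary.
\end{lemma}

\begin{proof}
{\bf A totally geodesic boundary.} Near the free boundary write $\bar g=dt^2+\bar g_t$, with $t$ the distance to it. Let $\beta=\II\oplus u^2g_{T^m}>0$, evaluated at $t=0$. Replace $\bar g_t$ by $\bar g_t+2\phi(t)\beta$, where $\phi$ is supported near $0$ and
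\[
\phi(0)=0,\quad \phi'(0)=1,\quad |\phi|\le\delta,\quad|\phi'|\le1,\quad\phi''\le\delta,\quad \phi''\le-\delta^{-1}\ \text{ where }|\phi'|\ge\delta.
\]
The Ricci tensor changes by $-\phi''(\beta+\operatorname{tr}\beta\,dt^2)+O(|\phi|+|\phi'|)$. So for small $\delta$ we keep \eqref{e:admissible}, and the free boundary of $C$ becomes totally geodesic. After an isotopy, $S$ meets it orthogonally. If $\rho$ is the distance to $S$, then $\nabla\rho$ is tangent to the free boundary near $S$.\\

{\bf Inserting the Schwarzschild metric.} Fix a small $\rho_1$ and a cutoff $\chi(\rho)$, equal to $1$ on $[0,\rho_1]$ and to $0$ beyond $2\rho_1$. For $0<a\ll\rho_1$ define on $\{\rho>a\}$
\[
\zeta=\chi\cdot(a/\rho)^{c-2},\qquad w=\sqrt{1-\zeta},\qquad g_a=g+(w^{-2}-1)\,d\rho^2,\qquad u_a=u\,w^{(1-a)/m}.
\]
We estimate on $\{a<\rho\le\rho_1\}$, with constants independent of $a$. Let $\mathcal A=\Hess_g\rho=\rho^{-1}\Pi+O(1)$, where $\Pi$ is an orthogonal projection of rank $c-1$, and let $H=\operatorname{tr}\mathcal A$. Note that $ww'=(c-2)\zeta/2\rho$.

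We compare tensors by identifying the $g_a$-unit vector $\nu=w\partial_\rho$ with $\partial_\rho$, and write $\equiv$ for equality up to $O(\zeta/\rho)$. The level sets of $\rho$ keep their metrics and now have shape operator $w\mathcal A$. The Gauss, Codazzi and Riccati equations give
\begin{align*}
\Ric_{g_a}&\equiv\Ric_g-ww'H\,\nu\otimes \nu+\zeta(H\mathcal A-\mathcal A^2)-ww'\mathcal A,\\
w^{-1}\Hess_{g_a}w&=(ww')'\,\nu\otimes \nu+ww'\mathcal A,\qquad\qquad \Hess_{g_a}u\equiv\Hess_gu.
\end{align*}
Since $(ww')'+ww'H\equiv0$ and $\zeta(H\mathcal A-\mathcal A^2)\equiv2ww'\mathcal A$, we get
\begin{equation}\label{e:schw}
\Ric_{g_a}-w^{-1}\Hess_{g_a}w\equiv\Ric_g,\qquad w^{-1}\Delta_{g_a}w\equiv0.
\end{equation}
With all Hessians taken in $g_a$,
\[
-m\frac{\Hess u_a}{u_a}=-m\frac{\Hess u}{u}-(1-a)\frac{\Hess w}{w}+(1-a)\Big[\Big(1-\frac{1-a}m\Big)\frac{dw^2}{w^2}-2\,\frac{du\,dw}{uw}\Big].
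\]
The coefficient of $dw^2/w^2$ is at least $a$. For $\rho\le2a$, completing the square bounds the bracket below by $-O(1/a)=-O(\zeta/\rho)$. For $\rho\ge2a$ the same bound holds, because $|dw|/w=O(\zeta/\rho)$. Also $a\,w^{-1}\Hess w\equiv0$. Together with \eqref{e:schw} and $\zeta\le a/\rho$, this shows that
\begin{equation}\label{e:loss}
\Ric_{\bar g_a}\ge\Ric_{\bar g}-O(a\rho^{-2})
\end{equation}
in the directions relevant to \eqref{e:admissible}.\\

{\bf Absorbing the error.} We have $\Hess_{g_a}\rho=ww'\,\nu\otimes\nu+w^2\mathcal A$. The vertical eigenvalue of $\Hess_{\bar g_a}\rho$ is $w^2\partial_\rho\log u+(1-a)ww'/m$. Hence, in $\bar g_a$,
\[
|\nabla\rho|\le1,\qquad\Hess\rho\ge-O(1),\qquad\Delta\rho\ge\frac1{2\rho}-O(1).
\]
Let $n'=\dim C+m$, $\tau=1-1/(4n')$ and $F=\epsilon\chi\rho^\tau$. On $\{\rho\le\rho_1\}$, with $\rho_1$ small and $\epsilon\le1$, the tensor \eqref{e:conformal} for $\bar g_a$ is at least
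\[
\epsilon\tau\rho^{\tau-2}\Big(\tfrac12-(n'-1)(1-\tau)-O(\rho^\tau)\Big)\ge\tfrac{\epsilon}{10}\rho^{\tau-2}.
\]
The loss in \eqref{e:loss} is $O(a^{1-\tau}\rho^{\tau-2})$, since $a\le\rho$. On $\{\rho\ge\rho_1\}$ the metric $e^{-2F}\bar g_a$ tends to $\bar g$ in $C^2$ as $\epsilon,a\to0$. We fix $\epsilon$ small, and then $a$ much smaller. Then $e^{-2F}\bar g_a$ satisfies \eqref{e:admissible} on $\{\rho>a\}$, with a uniform positive lower bound on the relevant Ricci curvatures.\\

{\bf A convex boundary.} In the coordinate $w$, the new metric on the base extends smoothly and evenly to $w=0$. So the face $\{w=0\}$ is totally geodesic. The old free boundary is still totally geodesic and is orthogonal to the new face, because the normal derivative of $\rho$ vanishes along it.

Make a further conformal change with $F=\delta\chi w$. The new face becomes strictly convex. All terms of \eqref{e:conformal} are $O(\delta)$, except those containing $\langle\nabla F,\nabla\log u_a\rangle$. Near $w=0$ the unbounded part of this quantity is a positive multiple of $\delta|\nabla w|^2/w$, and it enters with a positive sign. So \eqref{e:admissible} persists for small $\delta$.

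Restrict to $\{w\ge w_0\}$ with $w_0>0$ so small that the new face is still strictly convex. The warping function is now positive up to the boundary. Make the old face strictly convex by a small conformal change. Finally, round the corner by taking a regularized maximum of strictly convex defining functions of the two faces.
\end{proof}

\subsection{Closing the free boundary}

\begin{lemma}\label{l:close}
If $(g,u)$ is $m$-admissible on $C$, then for all small $\lambda>0$ the manifold $\Sp_m(C)$ has a metric with $\Ric>0$ which equals $g+\lambda^2du^2+\lambda^2u^2g_{S^m}$ away from the free boundary.
\end{lemma}

\begin{proof}
Let $t$ be the distance to the free boundary and $\sigma=t-t^2$. For small $t$ we have $\Hess\sigma\le-bg$ with $b>0$, and so $\sqrt\sigma$ satisfies \eqref{e:admissible}. Let $\Phi$ be a regularized minimum of two positive numbers which is concave, nondecreasing and homogeneous of degree one. The function $\Phi(u_1,u_2)$ equals $\sum u_i\partial_i\Phi$, and its Hessian is at most $\sum\partial_i\Phi\Hess u_i$. Thus $\Phi$ preserves \eqref{e:admissible}.

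For small $\delta$, the function $U=\Phi(u,\sqrt{\sigma/\delta})$, extended by $u$, satisfies \eqref{e:admissible} off the free boundary. We realize $\Sp_m(C)$ as the smooth hypersurface
\[
\{(x,y)\in C\times\R^{m+1}: |y|=\lambda U(x)\}.
\]
Near the free boundary it is the zero set of $|y|^2-\mu\sigma$, where $\mu=\lambda^2/\delta$. Put $\gamma^2=4\mu\sigma+\mu^2|\nabla\sigma|^2$. For small $\mu$ all principal curvatures are at least $\mu b/\gamma$, and those along $S^m$ equal $2/\gamma$. By the Gauss equation,
\[
\Ric\ge\frac{2b}{4\sigma+\mu|\nabla\sigma|^2}-O(1).
\]
This is positive on a region $\{t\le t_0\}$ independent of small $\lambda$. On $\{t\ge t_0\}$ the metric is $g+\lambda^2dU^2+\lambda^2U^2g_{S^m}$, which has $\Ric>0$ for small $\lambda$ by \eqref{e:warped} and \eqref{e:admissible}.
\end{proof}

\subsection{Proof of Proposition \ref{p:filling}(4)}

We keep the notation of Section \ref{ss:filling}. The complement of the tube $\Sigma\times D^3$ in $D^N$ is $D_-\times S^2$, where $D_-$ is a half ball of dimension $N-2$ with flat face $\Sigma$. Put $D_+=\Sigma\times[0,1]$ and $D=D_-\cup_\Sigma D_+$. The manifold in (4) is $\Sp_1(C^\flat)$, where
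\[
C^\flat=\big(C\cap(D_-\times S^2)\big)\cup(C_+\times S^2)\subset D\times S^2.
\]
Identify $D$ with a small geodesic ball in the unit sphere, with $\Sigma$ as its equatorial disc. Let $u$ be the cosine of the distance to the center. After a small conformal change, the product metric and $u$ are $1$-admissible on $D\times S^2$, and so is their restriction to $\Sigma\times S^2$.

We pass to $C^\flat$ by Lemma \ref{l:drill}, in the following order. By (D1), $N_0$ and $N_H$ are removed from $\Sigma$ by deleting successive discs $\Delta$ of codimension at least three. In a collar $\Sigma\times[-\epsilon,1]\subset D$, we remove $N_0\times[-\epsilon,\epsilon]$ by deleting first all the corresponding discs $\Delta\times\{\pm\epsilon\}$, and then the discs $\Delta\times[-\epsilon,\epsilon]$. We remove $N_H\times[-\epsilon,1]$ in the same way, using $\Delta\times\{-\epsilon\}$ and $\Delta\times[-\epsilon,1]$. In $D\times S^2$ we delete the products of these discs with $S^2$. What remains to be removed is a regular neighborhood of the rest of $R'$. By (D1), this is done by deleting discs disjoint from $D_+\times S^2$.

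Every operation in Lemmas \ref{l:drill} and \ref{l:close} is built from the given pair $(g,u)$, the distance to the boundary, and the distance to $S$. The submanifolds $S$ can be chosen $O(3)$-invariant near $D_+\times S^2$, and invariant under the reflection near $\Sigma\times S^2$. So both symmetries persist. In particular $Z\times S^2$ is totally geodesic.

Each $S$ which meets $\Sigma\times S^2$ crosses it orthogonally. Every operation therefore restricts to the same operation on this hypersurface, with the same codimension $c$, and the same $\tau$ works there. We choose the parameters small enough for the hypersurface as well. Then the induced metric on $Z\times S^2$ has $\Ric>0$. \qed

\subsection{Proof of Proposition \ref{p:metric}}

Cut the manifold of Proposition \ref{p:filling}(4) along $Z\times S^2$. One piece is $E=\overline{Y\setminus(Z\times D^3)}$. On the other, $O(3)$-invariance means that the metric is a warped product $g_Q+v^2g_{S^2}$, and $(g_Q,v)$ is $2$-admissible with empty free boundary. The metrics
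\[
h^s=g_Z+s^2v^2g_{S^2},\qquad 0<s\le1,
\]
on $Z\times S^2$ all have $\Ric>0$, by \eqref{e:warped}. Repeated use of Lemma \ref{l:drill} gives a $2$-admissible pair $(g_1,v_1)$ on $C_1$ which is unchanged near $Z$.

For (2), apply Lemma \ref{l:close}. The boundary of $\Sp_2(C_1)$ is totally geodesic, with metric $h^\lambda+\lambda^2dv^2$. For small $\lambda$ this is joined to $h^\lambda$ linearly, and then to $h^1$, through metrics with $\Ric>0$. Lemma \ref{l:neck} glues $\Sp_2(C_1)$ to $E$.

For (1), choose $s$ so small that $g_1+s^2v_1^2g_{S^2}$ has $\Ric>0$ on $C_1\times S^2$. Apply Lemma \ref{l:bundle} to this manifold and to $E$. By Remark \ref{r:equivariant}, the two resulting metrics on $\hat Z\times S^2$ are homothetic to members of the family
\begin{equation}\label{e:family}
g_Z+\epsilon^2e^{2\epsilon^2\varphi_0}\vartheta^2+s^2v^2g_{S^2},\qquad 0<s\le1,\quad 0<\epsilon\le\epsilon_0.
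\end{equation}
For $\epsilon_0$ small, these have $\Ric>0$ when $s=1$, and hence for all $s\le1$. On both sides $\hat Z\times S^2$ is strictly convex.

The metric on $\hat C_1\times S^2$ is a warped product whose base has convex free boundary. After a small conformal change there, it defines a $2$-admissible pair on $\hat C_1$. Use Lemma \ref{l:drill} to pass to $C_2$, and then apply Lemma \ref{l:close}. For small $\lambda$, the boundary of $\Sp_2(C_2)$ is still strictly convex. As in (2), its metric is joined through metrics with $\Ric>0$ to a member of the connected family \eqref{e:family}, and so to the boundary metric of $\hat E$. By Lemma \ref{l:neck}, the manifold $M=\hat E\cup\Sp_2(C_2)$ has a metric with $\Ric>0$. \qed

\end{document}
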